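\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\e}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\bc}{\mathbf c}
\newcommand{\br}{\bar\rho}
\newcommand{\slo}{\operatorname{sl}}
\newcommand{\pw}{\operatorname{pw}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{\bf Drift in the rotator lattice: Arnold diffusion\\ with optimal time in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}
We consider the a-priori stable system of identical rotators on $\Z^d$ with nearest-neighbour coupling $\e(1-\cos(q_n-q_m))$. We prove Arnold diffusion for this Hamiltonian as it stands, with no added perturbation and no genericity assumption. The shortest time in which the actions can grow by order one is $\e^{-2+o(1)}$ in every dimension. For $d\ge3$ and every $\e>0$ there are solutions with initial actions $O(\sqrt\e)$ along which an action grows like $(\e^2t)^{1/3}$ for all time. For $d=1,2$ we obtain a drift in time $\e^{-2-\delta}$ for every $\delta>0$. Optimality follows from a stability theorem that holds for all initial data and is uniform in the volume.
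\\[2mm]
Keywords: Arnold diffusion, rotator lattice, thermodynamic limit, diffusion time, shadowing
\\[1mm]
AMS subject classification: 37J40, 37K60, 70H08.

\section{Introduction and main results}

The actions of a nearly integrable Hamiltonian system can change by order one, however small the perturbation. Arnold \cite{Arn} found this in an example. The two basic questions since then have been whether a given system has such a drift, and how long the drift takes.

For a-priori unstable systems, whose unperturbed Hamiltonian already contains a pendulum, both questions have good answers. Following \cite{CG,Bs}, Berti, Biasco and Bolle \cite{BBB} constructed drifting orbits in time $O(\mu^{-1}|\ln\mu|)$, where $\mu$ is the size of the perturbation. They used no KAM tori, and they proved by a stability theorem that this time is optimal. For the crossing of resonances see \cite{DLS,CY,T}.

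A-priori stable systems, whose unperturbed Hamiltonian depends on the actions alone, are harder. In the convex analytic case with $N$ degrees of freedom, a perturbation of size $\e$ needs a time at least $\exp(c\,\e^{-1/(2N)})$ to produce a drift \cite{N,Po}. Drift is known for cusp-generic smooth perturbations \cite{BKZ,KZ,CX}, but these theorems do not decide the question for a Hamiltonian given in advance.

Infinite dimensional systems are proposed in \cite{BBB} as a further goal. The natural regime for a lattice is the thermodynamic limit, where $N\to\infty$ at fixed coupling and Nekhoroshev's estimate becomes empty. Long stability is known there for localized data \cite{FSW,BFG} and for most data \cite{W,CM,DH}. In particular, De Roeck and Huveneers \cite{DH} showed that the local energies of the rotator chain are stable, in mean square for the Gibbs measure, during any power of $1/\e$.

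On the side of instability, Bourgain and Kaloshin \cite{BK} constructed fast diffusion when $N$ grows as $\e\to0$. Kaloshin, Levi and Saprykina \cite{KLS} and Giuliani and Guardia \cite{GG} transported energy along infinite lattices of pendula. In these three works the interaction is designed for the purpose, and the lattices of \cite{KLS,GG} are a-priori unstable.

\medskip
In this paper we answer both questions for the standard rotator lattice, also called the classical XY model:
$$
{\cal H}_\e=\sum_{n\in\Z^d}\frac{p_n^2}{2}+\e\sum_{\{n,m\}:\,n\sim m}\big(1-\cos(q_n-q_m)\big).
$$
Here $n\sim m$ means that $n$ and $m$ are nearest neighbours. The equations of motion are
\begin{equation}
\dot q_n=p_n,\qquad \dot p_n=\e\sum_{m\sim n}\sin(q_m-q_n).\tag{${\cal S}_\e$}
\end{equation}
Every initial condition, bounded or not, has a unique global solution, because $q(t)-q(0)-tp(0)$ solves a globally Lipschitz equation in $\ell^\infty$. If $(q(t),p(t))$ solves $({\cal S}_\e)$, then
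\begin{equation}\label{scaling}
\big(q(at),\,a\,p(at)\big)\quad\mbox{solves}\quad({\cal S}_{a^2\e}).
\end{equation}

The drift will follow a prescribed \emph{profile}, that is, a map $g\in C^1([0,\infty),\ell^1(\Z))$. Writing $\|\cdot\|$ for the sup norm, we define its \emph{slope} and its \emph{power} by
$$
\slo(g):=\sup_{t,j}|g_{j+1}(t)-g_j(t)|,\qquad
\pw_\e(g):=\sup_t\,\big(\sqrt\e+\|g(t)\|\big)\,\|\dot g(t)\|_{\ell^1}.
$$

\begin{theorem}\label{thm:three}
Let $d\ge3$. There are $c,C>0$ such that, for every $\e>0$ and every profile with $\slo(g)\le c\sqrt\e$ and $\pw_\e(g)\le c\,\e^{3/2}$, system $({\cal S}_\e)$ has a solution with
$$
|p_n(t)-g_{n_1+n_2}(t)|\le C\sqrt\e\qquad\forall n\in\Z^d,\ \forall t\ge0 .
$$
In particular, for every $\e>0$ there is a solution with
\begin{equation}\label{growth}
\|p(0)\|\le C\sqrt\e,\qquad p_0(t)\ge C^{-1}(\e^2t)^{1/3}-C\sqrt\e\qquad\forall t\ge0 .
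\end{equation}
\end{theorem}

Thus the actions can rise, fall and travel through the lattice in any prescribed way, subject to two bounds. For the chain we obtain the same result with an arbitrarily small loss in the exponents, on any polynomial time scale.

\begin{theorem}\label{thm:one}
Let $d=1$. There are $c,C>0$ such that for every $\delta\in(0,1/3)$ there is $\e_0>0$ with the following property. If $0<\e\le\e_0$, $\slo(g)\le c\sqrt\e$ and $\pw_\e(g)\le\e^{3/2+\delta}$, then $({\cal S}_\e)$ has a solution with
$$
|p_n(t)-g_n(t)|\le\e^{1/2-\delta}\qquad\forall n\in\Z,\ \forall\, 0\le t\le\e^{-1/\delta}.
$$
In particular, there is a solution with $\|p(0)\|\le\e^{1/2-\delta}$ and $p_0(t)\ge1$ at some time $t\le C\e^{-2-\delta}$.
\end{theorem}

A solution of the chain is also a solution on $\Z^d$ depending on $n_1$ only, so this covers $d=2$. The next theorem shows that these rates are optimal. It makes no assumption on the solution.

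\begin{theorem}\label{thm:stab}
Put $D_\e(t):=(\e^{3/2}+\e^2|t|)^{1/3}\ln(2+\sqrt\e\,|t|)$. For each $d$ there is $C>0$ such that, for every $\e>0$, every solution of $({\cal S}_\e)$ and all $n,t$:
\begin{itemize}
\item[(i)] $\inf_mp_m(0)-CD_\e(t)\le p_n(t)\le\sup_mp_m(0)+CD_\e(t)$;
\item[(ii)] if $d=1$, then $|p_n(t)-p_n(0)|\le CD_\e(t)$.
\end{itemize}
\end{theorem}

Let $T_{\rm diff}(\e)$ be the infimum of the times $t>0$ for which some solution has $\|p(0)\|\le1/2$ and $\|p(t)\|\ge1$.

\begin{corollary}\label{cor}
In every dimension $T_{\rm diff}(\e)=\e^{-2+o(1)}$ as $\e\to0$. For $d\ge3$ and small $\e$,
$$
c\,\e^{-2}|\ln\e|^{-3}\le T_{\rm diff}(\e)\le C\e^{-2}.
$$
For $d=1$, the least time in which any action of any solution can change by $1$ is also $\e^{-2+o(1)}$.
\end{corollary}

The same exponent holds in finite boxes of side at least $\e^{-3/2-\delta}$, see Remark \ref{rem:box}. So for this model the time $\e^{-2}$ replaces Nekhoroshev's exponential time in large volume, and the result of \cite{DH} for typical data does not extend to all data. To our knowledge, Theorems \ref{thm:three} and \ref{thm:one} are the first proof of Arnold diffusion in an a-priori stable lattice with a standard interaction.

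The drift is collective: neighbouring actions stay close, and the energy is supplied by distant rotators. We prove nothing for a fixed finite number of rotators. We also leave open the logarithmic gap in Corollary \ref{cor} and the existence of solutions with bounded initial actions and unbounded growth for $d=1,2$.

\medskip
The exponent has a simple heuristic explanation. A bump of height $1$ and slope $\sqrt\e$ holds an energy $\e^{-1/2}$. In the frame that turns with them, a group of resonant rotators carries an energy current of order $\e^{3/2}$. The ratio is $\e^{-2}$.

The construction has two parts. First we find an a-priori unstable chain inside the lattice, whose cells are resonant pairs of rotators. For $d\ge3$ the cells are weakly coupled because a static twist of the angles makes two forces almost cancel, and the reduction is exact. For $d=1$ they are weakly coupled because adjacent cells turn at very different speeds. Averaging of this kind is familiar for rotator chains \cite{CEP,CEW}.

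Then we let all the pendula run along their separatrices. As in \cite{BBB}, each transition takes a logarithmic time, its phases are adjusted by an ergodization argument, and no invariant tori are needed. The choice of the sign of the energy exchange through the timing goes back to Treschev \cite{T}, see also \cite{GT}. We describe a transition by a boundary value problem in the manner of Shilnikov \cite{Sh}.

The main new difficulty is that infinitely many cells make errors for an infinite time, while conservation of energy and momentum prevents us from correcting each cell separately. We write the errors exactly as differences of currents. It then suffices to control one number per bond, the time integral of the excess energy current, and each pendulum can do this for the bond next to it.

The stability theorem uses no normal form. If $F$ varies on the scale $1/\lambda$, then $\sum_nF(p_n)$ is conserved up to a relative rate $\lambda^3$. This gives a maximum principle in space-time. For $d=1$ it also prevents the level lines of $p$ from moving across a site.

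\medskip
Section 2 contains the reductions and the shadowing theorem. Section 3 selects the transition times, and Section 4 derives the balance laws. Section 5 constructs the diffusion orbit. Section 6 proves the stability theorem and can be read independently. Two technical lemmas are proved in the Appendix.

\medskip\noindent
{\bf Notations:} We write $(\nabla I)_j:=I_{j+1}-I_j$ and $|n|:=\sum_i|n_i|$. Poisson brackets are normalized by $\dot f=\{f,H\}$. Infinite Hamiltonians are formal sums in which each variable occurs in finitely many terms, so their vector fields $X_H$ are well defined. Constants $C$ and $O(\cdot)$ never depend on $\mu$, on the site, on time or on the profile.

\section{Chains of rotators and pendula, and the reduction}

For $j\in\Z$ let $(\varphi_j,I_j)$ and $(\rho_j,\eta_j)$ be canonical pairs, with the angles lifted to $\R$. Fix $\kappa\in\{1,2\}$ and put
$$
\xi_a:=\varphi_{a+\kappa}-\varphi_a,\qquad \nu_a:=I_{a+\kappa}-I_a,\qquad
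E_j:=\frac{\eta_j^2}2+\cos\rho_j-1,\qquad h:=\sum_j\Big(\frac{I_j^2}2+E_j\Big).
$$
Our Hamiltonians depend on $\varphi$ only through $\chi:=\nabla\varphi$. We therefore use the variables $z=(\chi,I,\rho,\eta)\in(\ell^\infty)^4$ and the complex domains
$$
\cD_r:=\{z:\ \|\im\chi\|,\ \|\im\rho\|,\ \|\nabla I\|,\ \|\eta\|<r\}.
$$
We consider the system
\begin{equation}\label{chain}
\dot z=X_{h+\mu F}(z)+\cR(z,t),\qquad F=\sum_{a\in\Z}F_a,
\end{equation}
under the following assumptions, in which $M$ is a constant.
\begin{itemize}
\item[(H1)] $F_a$ is a real analytic function of the variables $\xi_i$, $(\nabla I)_i$, $\rho_i$, $\eta_i$ with $|i-a|\le M$. It is holomorphic and bounded by $M$ where $|\im\xi_i|,|\im\rho_i|,|(\nabla I)_i|,|\eta_i|<8$.
\item[(H2)] On that set $|F_a-f_a|\le M\mu^{1/4}$, where $f_a$ is holomorphic and, for real arguments,
$$
f_a=f^0_a+\re\big(e^{i\xi_a/2}\beta(\rho_a,\dots,\rho_{a+\kappa})\big).
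$$
The function $f_a^0$ depends only on $(\nabla I)_a$ and on the pendula $a,a+1$, and is $2\pi$-periodic in $\rho_a$ and in $\rho_{a+1}$. The function $\beta$ is a trigonometric polynomial of period $4\pi$ in each variable, and is unchanged when all its arguments increase by $2\pi$.
\item[(H3)] If all the arguments of $\beta$ except the first, or all except the second, are frozen at points of $2\pi\Z$, the resulting function is not constant.
\item[(H4)] $\cR:\cD_3\times\R\to(\ell^\infty)^4$ is continuous, holomorphic in $z$ and real for real $z$. Its supremum satisfies $\|\cR\|\le\mu^3$.
\end{itemize}

\begin{theorem}\label{thm:shadow}
Given $\kappa$ and $\beta$, there are $c_0>0$ and a $6$-periodic sequence $\bar I$ with values in $(0,1)$, and for every $M$ there is $\mu_0>0$, such that the following holds. Assume (H1)--(H4) with $0<\mu\le\mu_0$, and let $g$ be a profile with
$$
\slo(g)\le c_0,\qquad \pw_1(g)\le c_0\,\mu/|\ln\mu| .
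$$
Then (\ref{chain}) has a real solution with $z(t)\in\cD_3$ and
$$
\|I(t)-\bar I-g(t)\|\le\mu^{1/3}\qquad\mbox{for }0\le t\le t_*:=\mu\|\cR\|^{-1/2}.
$$
If $\cR=0$, this holds for all $t\ge0$.
\end{theorem}

The next two lemmas place such chains inside the rotator lattice.

\begin{lemma}\label{lem:ladder}
Let $d\ge3$, $\kappa=1$, $\mu=2\cos\alpha$, $\cR=0$ and
$$
F_a=-\cos\frac{\xi_a}2\,\cos\frac{\rho_{a+1}-\rho_a}2 .
$$
Then (H1)--(H4) hold. Every real solution of (\ref{chain}) gives a solution of $({\cal S}_{1/4})$ by
$$
q_n=\tfrac12\big(\varphi_j+(-1)^{n_3}(\rho_j+\pi)\big)+\alpha(n_1-n_2),\qquad
p_n=\tfrac12\big(I_j+(-1)^{n_3}\eta_j\big),\qquad j=n_1+n_2 .
$$
\end{lemma}

\begin{proof}
The assumptions hold with $f_a^0=0$ and $\beta=-\cos((\rho_{a+1}-\rho_a)/2)$. Put $Q_j^\pm=\frac12(\varphi_j\pm(\rho_j+\pi))$. Since $\sin(x+\alpha)+\sin(x-\alpha)=2\cos\alpha\sin x$, the ansatz solves $({\cal S}_{1/4})$ exactly when
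$$
\ddot Q_j^\pm=\tfrac12\sin(Q_j^\mp-Q_j^\pm)+\tfrac12\cos\alpha\sum_{|i-j|=1}\sin(Q_i^\pm-Q_j^\pm).
$$
The sum and the difference of these two equations are (\ref{chain}).
\end{proof}

\begin{lemma}\label{lem:nf}
Let $d=1$ and let $m\ge13$ be an integer. For $\omega$ large there are $F$ and $\cR$ satisfying (H1)--(H4) with $\kappa=2$, $\mu=\omega^{-4}$, $M$ independent of $\omega$, $\|\cR\|\le C_m\omega^{-m}$ and
$$
\beta(\rho_a,\rho_{a+1},\rho_{a+2})=\tfrac18\cos\rho_{a+1}\;e^{-i(\rho_a+2\rho_{a+1}+\rho_{a+2})/2},
$$
with the following property. To every real solution $z(t)\in\cD_3$ of (\ref{chain}) corresponds a solution of $({\cal S}_{1/2})$, on the same time interval, with
$$
p_{2j}=\tfrac12\big((-1)^j\omega+I_j-\eta_j\big)+O(\omega^{-1}),\qquad
p_{2j+1}=\tfrac12\big((-1)^j\omega+I_j+\eta_j\big)+O(\omega^{-1}).
$$
\end{lemma}

The proof is in the Appendix.

\section{Melnikov functions and ergodization}

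Let $\br(t):=4\arctan e^t$ be the separatrix from $0$ to $2\pi$. It satisfies
\begin{equation}\label{sep}
\dot\br=2\sin(\br/2)=2/\cosh t,\qquad \cos(\br/2)=-\tanh t .
\end{equation}
Let $i(b)\in\{1,2,3\}$ be the class of $b$ modulo $3$. In each transition all the pendula will go from $0$ to $2\pi$, those of class $1$ first and those of class $3$ last.

For $b-\kappa\le a\le b$, let $\beta_{ab}(\rho_b)$ be $\beta(\rho_a,\dots,\rho_{a+\kappa})$ with every $\rho_l$, $l\ne b$, frozen at $2\pi$ if $i(l)<i(b)$ and at $0$ if $i(l)>i(b)$. Put
$$
A_{ab}(\nu):=\int_\R e^{i\nu t/2}\,\frac d{dt}\beta_{ab}(\br(t))\,dt .
$$
There are finitely many such functions. They are analytic in $\nu\in\R$, because the integrand decays exponentially. By (H3), $A_{bb}$ and $A_{b-1,b}$ do not vanish identically, so their zeros are isolated.

We can therefore fix a $6$-periodic sequence $\bar I$ with $\bar I_1,\dots,\bar I_6\in(0,1)$ rationally independent and such that, with $\bar\nu_a:=\bar I_{a+\kappa}-\bar I_a$,
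$$
A_{bb}(\bar\nu_b)\ne0,\qquad A_{b-1,b}(\bar\nu_{b-1})\ne0\qquad\forall b .
$$
For each $b$ the numbers $\bar\nu_{b-\kappa},\dots,\bar\nu_b$ are rationally independent, since they involve at most five consecutive entries of $\bar I$.

Given real sequences $\xi$ and $\nu$, define
\begin{equation}\label{W}
W_{ab}(\tau):=\re\big(A_{ab}(\nu_a)\,e^{i(\xi_a+\nu_a\tau)/2}\big),\qquad m_b(\tau):=\sum_aW_{ab}(\tau),
\end{equation}
with $W_{ab}:=0$ unless $b-\kappa\le a\le b$. These functions extend holomorphically to complex $\tau$. To first order, $\mu W_{ab}(\tau)$ is the energy given up by pendulum $b$ through the coupling $a$ when it moves at time $\tau$. The pendulum returns to zero energy when $m_b(\tau)=0$.

\begin{lemma}\label{lem:erg}
There are $c_1,c_2,L_0>0$ with the following property. Let $\xi$ be arbitrary, $\|\nu-\bar\nu\|\le c_2$, $b\in\Z$ and $\varsigma=\pm1$. Then every interval of length $L_0$ contains a time $\tau$ with
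\begin{equation}\label{good}
m_b(\tau)=0,\qquad m_b'(\tau)\ge c_1,\qquad \varsigma W_{b-1,b}(\tau)\ge4c_1,\qquad |W_{b-2,b}(\tau)|\le c_1 .
\end{equation}
\end{lemma}

\begin{proof}
By periodicity there are finitely many cases $(b,\varsigma)$. Regard the $W_{ab}$ as functions of $\nu$ and of the phases $\phi_a=(\xi_a+\nu_a\tau)/2$, $b-\kappa\le a\le b$, on a torus of dimension $\kappa+1$.

Take $c>0$ smaller than all the numbers $|A_{bb}(\bar\nu_b)|$ and $|A_{b-1,b}(\bar\nu_{b-1})|$. For $\nu=\bar\nu$ choose a point $\phi^*$ where $W_{b-1,b}=\varsigma c$, $W_{bb}=-\varsigma c$ and $W_{b-2,b}=0$. Each of these equations has solutions with either sign of the derivative, unless the amplitude is zero. So we may require $\bar\nu_a\partial_{\phi_a}W_{ab}\ge0$ for each $a$, with strict inequality for $a=b-1,b$.

Then $m_b=0$ and $m_b'>0$ at $\phi^*$. By the implicit function theorem there are $c_1>0$ and a neighbourhood of $(\phi^*,\bar\nu)$ such that an orbit passing through it satisfies (\ref{good}) within time $1$.

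The linear flow with frequency $(\bar\nu_a/2)_a$ is minimal. By compactness, all its orbit segments of some fixed length enter a prescribed neighbourhood of $\phi^*$. The same holds for nearby frequencies.
\end{proof}

We now fix the constant of Theorem \ref{thm:shadow}:
\begin{equation}\label{c0}
c_0:=\min\Big\{\frac{c_1}{48},\ \frac{c_2}3,\ \frac14\min_a|\bar\nu_a|\Big\}.
\end{equation}

\section{The balance of momentum and energy}

Let $g$ be as in Theorem \ref{thm:shadow}. Put $I^*:=\bar I+g$ and $\nu_a^*:=I^*_{a+\kappa}-I^*_a$. By (\ref{c0}),
\begin{equation}\label{nustar}
\|\nu^*-\bar\nu\|\le2c_0,\qquad |\nu^*_a|\ge2c_0 .
\end{equation}
The currents of momentum and of energy needed to realize $I^*$ are
$$
\sigma_a:=\sum_{l\ge0}\dot g_{a-l\kappa},\qquad
U_a:=\sum_{l=a-\kappa+1}^aI^*_{l+\kappa}\sigma_l-\sum_{l\le a}I^*_l\dot g_l .
$$
They satisfy
\begin{equation}\label{target}
\dot I^*_j=\sigma_j-\sigma_{j-\kappa},\qquad U_j-U_{j-1}=\nu_j^*\sigma_j,\qquad
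\|\sigma\|,\|U\|\le3c_0\,\mu/|\ln\mu| .
\end{equation}

We compare them with the true currents. Put $S_a:=\partial F/\partial\xi_a$, $\gamma_a:=\frac12(\mu S_a+\sigma_a)$ and
$$
\Lambda_{ab}:=\mu\,\nu_b\,\partial_{\xi_b}F_a+\mu\{F_a,E_b\}+\frac{\mu^2}2\{F_a,F_b\}.
$$
We add to (\ref{chain}) two variables $x,Y\in\ell^\infty$, which have no influence on $z$:
\begin{equation}\label{xY}
\dot x_a=\mu S_a-\sigma_a,\qquad \dot Y_j=U_j+\sum_{a\le j<b}K_{ab},
\end{equation}
$$
K_{ab}:=\Lambda_{ab}-\Lambda_{ba}+{\bf 1}_{|a-b|=\kappa}\,(\gamma_ax_b-\gamma_bx_a).
$$
The matrix $K$ is antisymmetric and has bounded range. For $a<b$, the function $f_a$ does not depend on $\xi_b$, and $f_b$ depends neither on $\xi_a$ nor on pendulum $a$. Hence (H2) and Cauchy's estimates give, on $\cD_3$,
\begin{equation}\label{Klead}
K_{ab}=\mu\{F_a,E_b\}+O\big(\mu^{5/4}+\mu\|x\|\big)\qquad(a<b).
\end{equation}
Finally put $(Dx)_j:=x_{j+\kappa}-2x_j+x_{j-\kappa}$ and define the excess energy of cell $j$ by
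$$
e_j:=-\nu_j^*x_j-\tfrac12x_j(Dx)_j+E_j+\mu F_j .
$$

\begin{lemma}\label{lem:bal}
Along a solution of (\ref{chain}), (\ref{xY}) in $\cD_3$ with $I(0)=I^*(0)$ and $x(0)=Y(0)=0$,
\begin{align}
I_j-I^*_j&=x_j-x_{j-\kappa}+O(t\|\cR\|),\label{bal1}\\
e_j(t)-e_j(0)&=Y_j(t)-Y_{j-1}(t)+O\big((1+t)^2\|\cR\|\big).\label{bal2}
\end{align}
\end{lemma}

\begin{proof}
We have $\dot I_j=\mu(S_j-S_{j-\kappa})+O(\|\cR\|)$. With (\ref{target}) this gives (\ref{bal1}). It follows that $\nu=\nu^*+Dx+O(t\|\cR\|)$. Also $\dot\nu^*=D\sigma$.

Since $\{F_j,h\}=\sum_b(\nu_b\partial_{\xi_b}F_j+\{F_j,E_b\})$, we find
$$
\sum_b(\Lambda_{jb}-\Lambda_{bj})=\mu\{F_j,h+\mu F\}+\mu\{E_j,F\}-\mu\nu_jS_j
=\mu\dot F_j+\dot E_j-\mu\nu_jS_j+O(\|\cR\|).
$$
Insert $\mu\nu_jS_j=(\dot x_j+\sigma_j)(\nu_j^*+(Dx)_j)+O(t\|\cR\|)$ and use $\sigma+\frac12\dot x=\gamma$. Up to an error $O((1+t)\|\cR\|)$,
$$
\dot e_j=\nu_j^*\sigma_j+\gamma_j(Dx)_j-x_j(D\gamma)_j+\sum_b(\Lambda_{jb}-\Lambda_{bj})
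=U_j-U_{j-1}+\sum_bK_{jb}.
$$
By antisymmetry of $K$, the right side equals $\dot Y_j-\dot Y_{j-1}$.
\end{proof}

Since $\nu_j^*$ is bounded away from zero, this lemma reduces the control of all the actions to the control of $Y$.

\section{The diffusion orbit}

Put
$$
T:=16|\ln\mu|,\qquad R:=\mu^{3/4},\qquad \bc:=(\chi,I,x,Y),\qquad {\cal L}\bc:=(\chi+T\nabla I,I,x,Y).
$$
Near the saddle $\rho_j=2\pi k$, $\eta_j=0$ we use the stable and unstable coordinates
$$
s_j:=\eta_j-2\sin\frac{\rho_j-2\pi k}2,\qquad u_j:=\eta_j+2\sin\frac{\rho_j-2\pi k}2 .
$$
In these coordinates $E_j=s_ju_j/2$. The following lemma describes one transition, from the saddles $2\pi k$ at time $kT$ to the saddles $2\pi(k+1)$ at time $(k+1)T$. Its proof is in the Appendix.

\begin{lemma}\label{lem:trans}
Let $\mu$ be small and $k\ge0$. Let $\bc^0$ be real, with
$$
\|\nu^0-\bar\nu\|\le c_2,\qquad\|\nabla I^0\|\le2,\qquad\|x^0\|\le\mu^{2/5},
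$$
and let signs $\varsigma_j=\pm1$ be given. For all complex $(\bc,s,u')$ with $\|\bc-\bc^0\|,\|s\|,\|u'\|<R$, the system (\ref{chain}), (\ref{xY}) has a solution in $\cD_3$ on $[kT,(k+1)T]$ that goes from a point $(\bc,s,u)$ to a point $(\bc',s',u')$. The quantities $u,s',\bc'$ are holomorphic functions of $(\bc,s,u')$, and
\begin{equation}\label{cross}
\|u\|+\|s'\|+\|\bc'-{\cal L}\bc\|\le C\mu T^2 .
\end{equation}
Along the solution $x$ changes by $O(\mu T)$. For real data the solution is real, and
\begin{equation}\label{push}
0\le\varsigma_j(Y_j'-Y_j)\le C\mu\qquad\forall j .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:shadow}]
Let $B$ be the closed ball of radius $R/2$ in real $\ell^\infty$. A \emph{disc} is the graph of a real map $\Gamma:u\in B\mapsto(\bc,s)$ with $\|s\|\le R/2$ and Lipschitz constant at most $\mu^{1/5}$. Let $\Gamma_0$ be the constant map with $\chi=0$, $I=I^*(0)$ and $x=Y=s=0$. We construct discs $\Gamma_k$ with the following property.
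\begin{itemize}
\item[$(P_k)$] Every point of $\Gamma_k$ is the value at time $kT$ of a real solution in $\cD_3$ that starts on $\Gamma_0$. This solution has $\|x\|\le2\mu^{2/5}$ on $[0,kT]$, and $\|x\|\le\mu^{2/5}$, $\|Y\|\le\mu^{1/2}$ at time $kT$.
\end{itemize}
Assume $(P_k)$ and $kT\le t_*$. Since $t_*\ge\mu^{-1/2}\ge T$, the error terms in Lemma \ref{lem:bal} are $O(\mu^2)$ up to time $(k+1)T$.

\emph{Step 1: the next disc.} Let $\bc^0$ be the $\bc$-component of $\Gamma_k(0)$. By (\ref{bal1}), (\ref{nustar}) and (\ref{c0}) it satisfies the hypotheses of Lemma \ref{lem:trans}. We apply that lemma with $\varsigma_j=-1$ if $Y_j^0\ge0$ and $\varsigma_j=1$ otherwise.

By (\ref{cross}) and Cauchy's estimates, the functions $u$, $s'$ and $\bc'-{\cal L}\bc$ have Lipschitz constant at most $\epsilon:=C\mu^{1/4}T^2$ on the set $\|\bc-\bc^0\|,\|s\|,\|u'\|\le R/2$. This set contains $(\Gamma_k(v),u')$ for all $v,u'\in B$.

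For $u'\in B$, the map $v\mapsto u(\Gamma_k(v),u')$ is a contraction of $B$ into itself. Its fixed point $\psi_k(u')$ is $2\epsilon$-Lipschitz in $u'$. Define
$$
\Gamma_{k+1}(u'):=(\bc',s')\big(\Gamma_k(\psi_k(u')),u'\big).
$$
Its Lipschitz constant is at most $(1+2T)\,2\epsilon\mu^{1/5}+\epsilon\le\mu^{1/5}$, and $\|s'\|\le R/2$ by (\ref{cross}). So $\Gamma_{k+1}$ is a disc, and each of its points is reached by a solution coming from $\Gamma_k$.

\emph{Step 2: the bound on $Y$.} On $\Gamma_k$ we have $|Y_j-Y_j^0|\le R$. If $|Y_j|\ge\frac12\mu^{1/2}$, then $Y_j$ has the sign of $Y_j^0$, and (\ref{push}) gives $|Y_j'|\le|Y_j|$. Otherwise $|Y_j'|\le\frac12\mu^{1/2}+C\mu$. In both cases $|Y_j'|\le\mu^{1/2}$.

\emph{Step 3: the bound on $x$.} During the transition $\|x\|\le\mu^{2/5}+C\mu T\le2\mu^{2/5}$. At the times $0$ and $(k+1)T$ we have $E_j=O(R^2)$. Hence (\ref{bal2}) and (\ref{nustar}) give, at time $(k+1)T$,
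$$
2c_0|x_j|\le2\|x\|^2+2\|Y\|+C\mu\le C\mu^{1/2}.
$$
So $\|x\|\le\mu^{2/5}$ for small $\mu$, and $(P_{k+1})$ holds.

\emph{Conclusion.} If $\cR\ne0$, we take a solution given by $(P_k)$ for the first $k$ with $kT>t_*$. If $\cR=0$, the induction never stops. Since the $\psi_k$ are uniform contractions, the limits $u^{(k)}:=\lim_l\psi_k\circ\dots\circ\psi_l(0)$ exist and satisfy $u^{(k)}=\psi_k(u^{(k+1)})$. The corresponding transitions join into a solution on $[0,\infty)$. In both cases (\ref{bal1}) gives $\|I-I^*\|\le C\mu^{2/5}\le\mu^{1/3}$.
\end{proof}

We shall use the following profiles. Let $c\le1$, let $G\in C^1([0,\infty))$, and put
$$
\langle G\rangle:=(\e+G^2)^{1/2},\qquad g_j:=G\,e^{-a|j|},\qquad a:=c\sqrt\e/\langle G\rangle\le1 .
$$
Then $\slo(g)\le c\sqrt\e$ and $|\dot g_j|\le|\dot G|(1+a|j|)e^{-a|j|}$. Therefore
\begin{equation}\label{bump}
\pw_\e(g)\le C'\e^{-1/2}\sup_t\,(\e+G^2)|\dot G| ,
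\end{equation}
where $C'$ depends only on $c$. If $G$ is defined by $G^3/3+\e G=\gamma t$ with a constant $\gamma>0$, then
\begin{equation}\label{cubic}
g(0)=0,\qquad \pw_\e(g)\le C'\gamma\,\e^{-1/2},\qquad g_0(t)\ge(3\gamma t)^{1/3}-\sqrt\e .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:three}]
Both the hypotheses and the conclusion are invariant under (\ref{scaling}), so we may take $\e=1/4$. In Lemma \ref{lem:ladder} fix $\alpha$ so that $\mu=2\cos\alpha\in(0,\mu_0]$. If $c$ is small enough, Theorem \ref{thm:shadow} applies to the profile $2g$, with $\cR=0$. The resulting solution of $({\cal S}_{1/4})$ satisfies $|p_n-g_{n_1+n_2}|\le3$ for all $t\ge0$. For (\ref{growth}), use (\ref{cubic}) with $\gamma=c\,\e^2/C'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
Rescale to coupling $1/2$ by (\ref{scaling}). The profile becomes $\tilde g(t)=(2\e)^{-1/2}g((2\e)^{-1/2}t)$. The profile $j\mapsto2\tilde g_{2j}$ has slope at most $4c$ and power $\pw_1\le C\e^\delta$. We take $c=c_0/4$.

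Apply Lemma \ref{lem:nf} with $\omega=\e^{-\delta/5}$, so that $\mu=\e^{4\delta/5}$. Choose $m=m(\delta)$ so large that $t_*\ge\e^{-1/\delta}$ for small $\e$. Since $C\e^\delta\le c_0\mu/|\ln\mu|$ for small $\e$, Theorem \ref{thm:shadow} applies. It gives a solution of $({\cal S}_{1/2})$ with $|\tilde p_n-\tilde g_n|\le\omega$ up to time $t_*$.

Scaling back gives $|p_n-g_n|\le\sqrt{2\e}\,\omega\le\e^{1/2-\delta}$ up to time $\e^{-1/\delta}$. For the last assertion, use (\ref{cubic}) with $\gamma=\e^{2+\delta}/C'$, up to the time at which $G=2$.
\end{proof}

\begin{remark}
Consider the chain whose couplings are alternately $\e$ and $\mu\e$, with $\mu$ small and fixed. In the variables (\ref{dimer}) below it is a system (\ref{chain}) with $\kappa=1$, $F_a=\cos\zeta_a$ and $\cR=0$. Hence it has solutions satisfying (\ref{growth}) for every $\e>0$.
\end{remark}

\section{The stability result and the optimal time}

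By (\ref{scaling}) we may take $\e=1$, so that $|\dot p_n|\le2d$. In this section constants depend only on $d$. For $0<\lambda\le1$ and a level $\bar p\in\R$, put
$$
G(p):=\frac1{1+e^{-\lambda(p-\bar p)}},\qquad \psi:=G(1-G),\qquad w_n:=e^{-\lambda^2|n|}.
$$
Then $\psi\le\min\{G,1-G\}\le e^{-\lambda|p-\bar p|}$ and $\psi(p+y)\le e^{\lambda|y|}\psi(p)$. Moreover
\begin{equation}\label{der}
|F^{(k)}|\le C\lambda^k\psi\qquad\mbox{for }F\in\{G,\psi\},\ k=1,2,3 .
\end{equation}
For $A\subset\Z^d$, let $\partial A$ be the set of sites of $A$ that have a neighbour outside $A$.

\begin{lemma}\label{lem:step}
If $F\in\{G,\psi\}$, $A\subset\Z^d$ and $0\le t''-t'\le1/\lambda$, then
$$
\Big|\sum_{n\in A}w_n\big(F(p_n(t''))-F(p_n(t'))\big)\Big|
\le C\lambda^2\sum_{n\in A}w_n\psi(p_n(t'))+C\sum_{n\in\partial A}w_n\psi(p_n(t')).
$$
\end{lemma}

\begin{proof}
On $[t',t'']$, each $\psi(p_n)$ is comparable to its value at $t'$, which we call $\psi_n$. The derivative of $\sum_Aw_nF(p_n)$ is a sum over bonds. A bond from $n\in A$ to a site outside $A$ contributes $O(\lambda w_n\psi_n)$. After integration, these bonds give the last term.

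A bond $\{n,m\}$ inside $A$ contributes
$$
(w_n-w_m)F'(p_m)\sin(q_m-q_n)+w_n\,Q(p_n,p_m)\,\frac d{dt}\cos(q_m-q_n),
$$
where $Q(a,b):=(F'(a)-F'(b))/(a-b)$. The first term is $O(\lambda^3w_m\psi_m)$. For the second we use
$$
|Q(a,b)|+\lambda^{-1}|\nabla Q(a,b)|\le C\lambda^2(\psi(a)+\psi(b)).
$$
For $|a-b|\ge1/\lambda$ this follows from (\ref{der}) and the definition of $Q$. For $|a-b|\le1/\lambda$ it follows from $Q=\int_0^1F''(b+s(a-b))\,ds$. An integration by parts now bounds the time integral of the second term by $C\lambda^2(w_n\psi_n+w_m\psi_m)$.
\end{proof}

By translation invariance and reversibility it suffices to consider the site $0$ and a time $t>0$. Let $\gamma\in(0,1/2)$ be a small constant, to be fixed in terms of $d$. Put
$$
\lambda:=\gamma(1+t)^{-1/3},\qquad m:=\lceil\lambda t\rceil,\qquad t_k:=kt/m,\qquad
D:=(2d+3)\,\lambda^{-1}\ln(1/\lambda).
$$
Then
\begin{equation}\label{small}
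t_{k+1}-t_k\le1/\lambda,\qquad m\lambda^2\le2\gamma^2,\qquad e^{-\lambda D}\sum_nw_n\le C\lambda^3 .
\end{equation}
Once $\gamma$ is fixed, $D\le CD_1(t)$.

\begin{lemma}\label{lem:path}
There is a finite path in $\Z^d\times\{0,\dots,m\}$ from $(0,m)$ to $\Z^d\times\{0\}$ with the following properties. Each step moves to a neighbouring site or decreases $k$ by one, and $p_n(t_k)\ge p_0(t)-D$ at every vertex $(n,k)$ of the path.
\end{lemma}

\begin{proof}
Take $\bar p=p_0(t)$ and call $(n,k)$ \emph{high} if $p_n(t_k)\ge\bar p-D$. Let $B_k$ be the set of sites $n$ such that $(n,k)$ can be reached from $(0,m)$ by the allowed steps through high vertices. Put $M_k:=\sum_{n\in B_k}w_nG(p_n(t_k))$. Then $M_m\ge1/2$.

Let $A$ consist of $B_k$ and its neighbours, so that $\partial A\subset A\setminus B_k$. A site of $A\setminus B_k$ is not high at time $t_k$. A site of $B_k\setminus B_{k-1}$ is not high at time $t_{k-1}$. Hence $G(p_n(t_{k-1}))\le Ce^{-\lambda D}$ on $\partial A$ and on $A\setminus B_{k-1}$. Lemma \ref{lem:step} and (\ref{small}) give
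$$
M_k\le(1+C\lambda^2)M_{k-1}+C\lambda^3 .
$$
If $B_0$ were empty, we would get $M_m\le Cm\lambda^3\le C\gamma$. This is false for small $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Lemma \ref{lem:path} gives $p_0(t)\le\sup_np_n(0)+D$. The symmetry $(q,p)\mapsto(-q,-p)$ gives the lower bound, and (i) follows.

For (ii), let $d=1$ and suppose that $|p_0(t)-p_0(0)|\ge4D$. By the same symmetry we may assume $p_0(t)\ge p_0(0)+4D$. Take $\bar p=p_0(0)+2D$.

Lemma \ref{lem:path} gives a path from $(0,m)$ to $k=0$ on which $p\ge\bar p+D$. Applied to the solution $(q(t-\cdot),-p(t-\cdot))$, it gives a path from $(0,0)$ to $k=m$ on which $p\le\bar p-D$. At height $k$ these paths occupy disjoint intervals $H_k$ and $L_k$ of $\Z$. We have $0\in H_m$ and $0\in L_0$, and we can choose
$$
a_k\in L_k\cap L_{k+1},\qquad b_k\in H_k\cap H_{k+1}.
$$
So the order of $L_k$ and $H_k$ does not depend on $k$. After reflecting $\Z$ if necessary, $L_k$ lies to the left of $H_k$.

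Let $J_k$ be the set of sites strictly between $L_k$ and $H_k$. Define
$$
G_k(n):=\begin{cases}0&n\le\max L_k,\\ G(p_n(t_k))&n\in J_k,\\ 1&n\ge\min H_k,\end{cases}
\qquad M_k:=\sum_nw_nG_k(n),\qquad N_k:=\sum_{n\in J_k}w_n\psi(p_n(t_k)).
$$
Let $A=[a_k,b_k]$ and $i\in\{k,k+1\}$. Then $J_i\subset A\subset J_i\cup L_i\cup H_i$, so by (\ref{small})
$$
M_i=\sum_{n\in A}w_nG(p_n(t_i))+\sum_{n>b_k}w_n+O(\lambda^3),\qquad
N_i=\sum_{n\in A}w_n\psi(p_n(t_i))+O(\lambda^3).
$$
Since $\partial A=\{a_k,b_k\}$, Lemma \ref{lem:step} gives
$$
|M_{k+1}-M_k|+|N_{k+1}-N_k|\le C\lambda^2N_k+C\lambda^3 .
$$
By (\ref{small}) it follows first that $N_k\le C(N_0+\lambda)$, and then that
$$
M_m-M_0\le C\gamma^2N_0+C\gamma .
$$
On the other hand, $G_0(n)=0$ for $n\le0$ and $G_m(n)=1$ for $n\ge0$. As $J_0\subset\{n>0\}$ and $\psi\le1-G$,
$$
M_m-M_0\ge1+\sum_{n>0}w_n(1-G_0(n))\ge1+N_0 .
$$
For small $\gamma$ these two bounds contradict each other.
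\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For small $\e$ and $t\le\e^{-2}$ we have $D_\e(t)\le C(\e^{3/2}+\e^2t)^{1/3}|\ln\e|$. By Theorem \ref{thm:stab}, each of the changes considered in the corollary therefore takes a time at least $c\,\e^{-2}|\ln\e|^{-3}$. The upper bounds follow from Theorems \ref{thm:three} and \ref{thm:one}. In the proof of the latter, $p_0$ increases by more than $1$.
\end{proof}

\begin{remark}\label{rem:box}
Consider the box $\max_i|n_i|\le N$ with free boundary conditions. Its solutions extend to $\Z^d$ by even reflections, so Theorem \ref{thm:stab} holds uniformly in $N$.

Conversely, let $(q,p)$ be a solution on $\Z^d$, and let $(q',p')$ be the solution in the box with the same initial data. Let $\delta_k(t)$ be the maximum of $|q_n-q_n'|$ over $\max_i|n_i|\le N-k$. Then $\delta_0\le2d\e t^2$ and $\delta_k(t)\le4d\e\int_0^t(t-s)\delta_{k-1}(s)\,ds$. By iteration,
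$$
|p_0(t)-p_0'(t)|\le\sqrt{4d\e}\;\frac{(\sqrt{4d\e}\,t)^{2N+1}}{(2N+1)!},
$$
which is $O(\sqrt\e)$ for $N\ge C\sqrt\e\,t$. Hence Corollary \ref{cor} holds in these boxes whenever $N\ge\e^{-3/2-\delta}$ for some fixed $\delta>0$. For $d\ge3$ it is enough that $N\ge C\e^{-3/2}$.
\end{remark}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:nf}]
Introduce the variables
\begin{equation}\label{dimer}
\varphi_j=q_{2j}+q_{2j+1},\quad \rho_j=q_{2j+1}-q_{2j}-\pi,\quad
I_j=p_{2j}+p_{2j+1},\quad \eta_j=p_{2j+1}-p_{2j},
\end{equation}
and put $\zeta_j:=\frac12(\chi_j-\rho_j-\rho_{j+1})$. Then $({\cal S}_{1/2})$ is the system with Hamiltonian $h+V$, where $V:=\sum_j\cos\zeta_j$. After we replace $I_j$ by $(-1)^j\omega+I_j$, the Hamiltonian becomes
$$
\omega N+h+V,\qquad N:=\sum_j(-1)^jI_j .
$$
Put $\epsilon_j:=(-1)^{j+1}$ and $w_j:=e^{i\epsilon_j\zeta_j}$. The flow of $N$ is a translation of $\chi$. It multiplies each $w_j$ by $e^{it}$ and preserves $h$. Averages below are taken along this flow.

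\emph{Step 1: local Hamiltonians.} Call a Hamiltonian \emph{local} if it is the sum of the even translates of a polynomial in the variables $e^{\pm i\zeta_j}$, $e^{\pm i\rho_j}$, $(\nabla I)_j$, $\eta_j$. This class is closed under averaging, under Poisson brackets, and under brackets with $h$ and $N$. The vector fields of $h$, of $N$ and of local Hamiltonians are holomorphic and bounded on every $\cD_r$.

If $B$ is local and $O(1/\omega)$, the time-one map of $X_B$ is $O(1/\omega)$-close to the identity on any given $\cD_r$. By Taylor's formula, the pull-back of $X_H$ under this map is the vector field of a truncation of the Lie series $H+\{H,B\}+\frac12\{\{H,B\},B\}+\cdots$, plus a holomorphic field of size $O(\omega^{-m})$. We make finitely many such transformations, starting from a large $r$, so all the remainders are $O(\omega^{-m})$ on $\cD_3$. Below, the other error terms denote local Hamiltonians that are polynomials in $1/\omega$.

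\emph{Step 2: averaging.} Let $L:=\{\cdot,h\}$ and
$$
B:=\re\sum_j\sum_{k=0}^3(-1)^k(i\omega)^{-k-1}L^kw_j .
$$
Then $\{B,\omega N+h\}=V-\omega^{-4}V_4$, where $V_4:=\re\sum_jL^4w_j$ has zero average.

The coefficient of $\omega^{-1}$ in $B$ depends only on the angles, and that of $\omega^{-2}$ is linear in the momenta. Hence $\{V,B\}=O(\omega^{-2})$, with a leading term that depends only on the angles. It follows that $\{\{V,B\},B\}=O(\omega^{-4})$. This double bracket contains only odd harmonics, so it has zero average. The new Hamiltonian is
$$
\omega N+h+\tfrac12\{V,B\}+\tfrac13\{\{V,B\},B\}+\omega^{-4}V_4+O(\omega^{-5}).
$$
It has the form $\omega N+h+Z+V'$, where $Z=O(\omega^{-2})$ is invariant under the flow of $N$, and $V'=O(\omega^{-l})$ has zero average, with $l=2$.

Given such a form with $l\ge2$, take $B'=O(\omega^{-l-1})$ of zero average with $\{B',\omega N\}=V'$. Its time-one map gives
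$$
\omega N+h+Z+\{h+Z,B'\}+O(\omega^{-2l-1}),
$$
and $\{h+Z,B'\}$ has zero average. So $l$ increases by one, while $Z$ changes by $O(\omega^{-5})$. We stop at $l=m$. Averaging $\frac12\{V,B\}$, we obtain
\begin{equation}\label{Z}
Z=\frac14\re\sum_{a,b}\sum_{k=1}^3(-1)^k(i\omega)^{-k-1}\{\bar w_a,L^kw_b\}+O(\omega^{-5}).
\end{equation}

\emph{Step 3: the leading terms.} Put $\delta_b:=L\zeta_b=\frac12((\nabla I)_b-\eta_b-\eta_{b+1})$. Then
$$
L\delta_b=-\tfrac12(\sin\rho_b+\sin\rho_{b+1}),\qquad
L^2\delta_b=-\tfrac12(\eta_b\cos\rho_b+\eta_{b+1}\cos\rho_{b+1}).
$$
Omitting the index $b$,
$$
Lw=i\epsilon\delta\,w,\qquad L^2w=(i\epsilon L\delta-\delta^2)w,\qquad
L^3w=(i\epsilon L^2\delta-3\delta L\delta-i\epsilon\delta^3)w .
$$
We have $\{\bar w_a,\cdot\}=-i\epsilon_a\bar w_a\{\zeta_a,\cdot\}$, $\{\zeta_a,\delta_b\}={\bf 1}_{a=b}$ and $\{\zeta_a,L\delta_b\}=0$. The only nonzero brackets $\{\zeta_a,L^2\delta_b\}$ are
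$$
\{\zeta_a,L^2\delta_a\}=\tfrac14(\cos\rho_a+\cos\rho_{a+1}),\qquad
\{\zeta_a,L^2\delta_{a+1}\}=\{\zeta_{a+1},L^2\delta_a\}=\tfrac14\cos\rho_{a+1}.
$$
Substituting in (\ref{Z}) and dropping constants, we get
$$
Z=-\frac1{2\omega^3}\sum_a\epsilon_a\delta_a+\frac1{\omega^4}\sum_af_a+O(\omega^{-5}),
$$
$$
f_a=\tfrac34\delta_a^2-\tfrac18\cos\rho_a+\tfrac18\cos\rho_{a+1}\cos(\zeta_a+\zeta_{a+1}).
$$
Rearranging the sum shows that $\sum_a\epsilon_a\delta_a=N$. With $\kappa=2$,
$$
\zeta_a+\zeta_{a+1}=\tfrac12(\xi_a-\rho_a-2\rho_{a+1}-\rho_{a+2}).
$$
So $f_a$ has the form (H2) with the stated $\beta$, and this $\beta$ satisfies (H3).

A monomial $e^{i\sum k_j\zeta_j}$ is invariant under the flow of $N$ exactly when $\sum(-1)^jk_j=0$. Its exponent is then an integer combination of the $\zeta_a+\zeta_{a+1}$. Thus $Z$ depends on $\varphi$ only through the $\xi_a$.

The Hamiltonian is now $\omega'N+h+\mu F$, with $\omega'=\omega-\frac12\omega^{-3}$, $\mu=\omega^{-4}$ and $F$ as in (H1), (H2). The vector field has in addition a remainder $O(\omega^{-m})$. Passing to the frame that moves with the flow of $\omega'N$ removes this term of the Hamiltonian and turns the remainder into $\cR(z,t)$. This last change leaves $I$ and $\eta$ fixed, and the earlier ones move them by $O(1/\omega)$.
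\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:trans}]
We shall use the following fact twice.
\begin{itemize}
\item[$(*)$] A holomorphic map from a ball of radius $r$ in a complex Banach space into the concentric ball of radius $r/8$ has a unique fixed point. It depends holomorphically on holomorphic parameters, and it is real if the map commutes with conjugation.
\end{itemize}
Indeed, by Cauchy's estimates the map is a contraction of the ball of radius $r/2$. The maps below are bounded and have holomorphic components, so they are holomorphic.

The assumptions are unchanged by a translation of time, and by a translation of all the $\rho_j$ by $2\pi$. So we may take $k=0$.

\emph{Step 1: the times.} Form the functions (\ref{W}) with the sequences $\xi^0,\nu^0$ of $\bc^0$. By Lemma \ref{lem:erg}, choose
$$
\tau_b\in\big[\,i(b)T/4,\ i(b)T/4+L_0\,\big]
$$
satisfying (\ref{good}) with the sign $\varsigma_{b-1}$. Round each $\tau_b$ to a multiple of $\mu$. Then (\ref{good}) holds up to errors $O(\mu)$, and the $\tau_b$ take finitely many values.

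\emph{Step 2: pseudo-solutions.} Let $\theta\in\ell^\infty$ be complex, with $\|\theta\|<\mu^{1/10}$. Write
$$
\rho_j(t)=\br(t-\tau_j+\theta_j)+y_j(t),\qquad v_j:=\eta_j-2\sin(\rho_j/2).
$$
The equations of pendulum $j$ are $\dot\rho=2\sin(\rho/2)+v+O(\mu)$ and $\dot v=-\cos(\rho/2)\,v+O(\mu)$. By (\ref{sep}), omitting the index $j$, they read
$$
\dot y=-\tanh(t-\tau)\,y+v+{\cal N}_1,\qquad \dot v=\tanh(t-\tau)\,v+{\cal N}_2,
$$
$$
|{\cal N}_1|+|{\cal N}_2|\le C\big(\mu+(|\theta|+|y|)(|y|+|v|)\big).
$$
The boundary conditions of the lemma are $v(0)=s$ and $v(T)=u'$. We impose also $y(\tau)=0$, and we allow $v$ to jump at $\tau$. With $\phi(t):=\cosh(t-\tau)$, the problem becomes
\begin{align*}
v(t)&=\frac{\phi(t)}{\phi(0)}\,s+\int_0^t\frac{\phi(t)}{\phi(t')}\,{\cal N}_2\,dt'&&(t<\tau),\\
v(t)&=\frac{\phi(t)}{\phi(T)}\,u'-\int_t^T\frac{\phi(t)}{\phi(t')}\,{\cal N}_2\,dt'&&(t>\tau),\\
y(t)&=\int_\tau^t\frac{\phi(t')}{\phi(t)}\,(v+{\cal N}_1)\,dt' .
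\end{align*}
On its range of integration, each kernel is at most $2e^{-|t-t'|}$. The other unknowns are $\hat I:=I-I(0)$ and $\hat\chi:=\chi-\chi(0)-t\nabla I(0)$. Their equations have the form
$$
\hat I=\int_0^tO(\mu)\,dt',\qquad \hat\chi=\int_0^t\big(\nabla\hat I+O(\mu)\big)\,dt' .
$$

We work with the sup norm on bounded $\ell^\infty$-valued functions that are continuous between the times $\tau_j$. On the ball of radius $\mu^{1/2}$ for $(y,v,\hat I,\hat\chi)$, the point $z(t)$ lies in $\cD_3$. The integral equations define a map on this ball, where we insert the new $v$ in the formula for $y$ and the new $\hat I$ in the formula for $\hat\chi$. Its image has size $O(R+\mu^{3/5}+\mu T^2)$.

By $(*)$ there is a fixed point, holomorphic in $(\bc,s,u',\theta)$. The equations then give
\begin{equation}\label{sizes}
\|y\|+\|v\|=O(R),\qquad \|\hat I\|=O(\mu T),\qquad \|\hat\chi\|=O(\mu T^2).
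\end{equation}
In particular, $z(t)$ stays within $O(\mu^{2/3})$ of the curve
$$
z^0(t):=\big(\chi^0+t\nabla I^0,\ I^0,\ \br(t-\tau+\theta),\ \dot\br(t-\tau+\theta)\big).
$$

\emph{Step 3: the Melnikov approximation.} We claim that
\begin{equation}\label{mel}
\int_0^T\{F_a,E_b\}\,dt=W_{ab}(\tau_b-\theta_b)+O(\mu^{1/5}).
\end{equation}
Replacing $F_a$ by $f_a$ and $z$ by $z^0$ costs $O(\mu^{1/4}T)$. The new integrand vanishes unless $b-\kappa\le a\le b$, and it is $O(e^{-|t-\tau_b|})$.

The other pendula that enter $f_a$ have classes different from $i(b)$. For $|t-\tau_b|\le T/8$ they are within $O(e^{-T/8})=O(\mu^2)$ of the saddles used to define $\beta_{ab}$. So, with an error $O(\mu^2)$, we may freeze them there and integrate over $\R$.

The term $f_a^0$ then gives the integral of a total derivative, which is zero by periodicity. The other term gives $W_{ab}(\tau_b-\theta_b)$ after a shift of the contour. This proves (\ref{mel}).

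\emph{Step 4: removing the jumps.} By (\ref{sizes}), $E_b(0)$ and $E_b(T)$ are $O(R^2)=O(\mu^{3/2})$. For $t\ne\tau_b$ we have $\dot E_b=-\mu\sum_a\{F_a,E_b\}+O(\mu^3)$. By (\ref{mel}), the jump of $E_b$ at $\tau_b$ is
$$
\Delta_b(\theta)=\mu\,m_b(\tau_b-\theta_b)+O(\mu^{6/5})=-\mu\,m_b'(\tau_b)\,\theta_b+O(\mu^{6/5}).
$$
Hence the map
$$
\theta\longmapsto\Big(\theta_b+\frac{\Delta_b(\theta)}{\mu\,m_b'(\tau_b)}\Big)_{b\in\Z}
$$
sends the ball of radius $\mu^{1/10}$ into a ball of radius $O(\mu^{1/5})$. By $(*)$ there is $\theta=O(\mu^{1/5})$, holomorphic in $(\bc,s,u')$, for which all the $\Delta_b$ vanish.

At $\tau_b$ the angle $\rho_b$ is continuous, and both one-sided limits of $\eta_b$ are close to $2$. So $\Delta_b=0$ means that $\eta_b$ is continuous. We have found a true solution of (\ref{chain}), and it is real for real data. We obtain $x$ and $Y$ by integrating (\ref{xY}), and both change by $O(\mu T)$.

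\emph{Step 5: the estimates.} The bound on $\bc'-{\cal L}\bc$ follows from (\ref{sizes}). The function $\tilde u:=\eta_j+2\sin(\rho_j/2)$ is bounded and satisfies
$$
\dot{\tilde u}=\cos(\rho_j/2)\,\tilde u+O(\mu),\qquad \tilde u(0)=u_j,\qquad \tilde u(T)=s_j' .
$$
The real part of $\cos(\rho_j/2)$ is at least $1/2$ on $[0,T/8]$ and at most $-1/2$ on $[7T/8,T]$. Since $e^{-T/16}=\mu$, both $u_j$ and $s_j'$ are $O(\mu)$. This proves (\ref{cross}).

Finally, let the data be real. Along the solution $\|x\|=O(\mu^{2/5})$. By (\ref{xY}), (\ref{Klead}), (\ref{mel}) and $\theta=O(\mu^{1/5})$,
$$
Y_j'-Y_j=\mu\big(W_{j,j+1}(\tau_{j+1})+W_{j-1,j+1}(\tau_{j+1})+W_{j,j+2}(\tau_{j+2})\big)+\int_0^TU_j\,dt+O(\mu^{6/5}).
$$
By (\ref{target}) and (\ref{c0}), the integral has modulus at most $48c_0\mu\le c_1\mu$. By (\ref{good}),
$$
\varsigma_j(Y_j'-Y_j)\ge(4c_1-2c_1-c_1)\,\mu-O(\mu^{6/5})\ge0 .
$$
The same formula gives the upper bound in (\ref{push}).
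\end{proof}

\end{document}
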